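\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cost}{\operatorname{cost}}

\begin{document}

\title{Limit shape and cutoff for the Fredrickson-Andersen\\ one spin facilitated model at every density}
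\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the Fredrickson-Andersen one spin facilitated model (FA-1f), a site having an empty neighbor is resampled at rate one, and becomes empty with probability $q$. We consider this non attractive dynamics in any dimension $d\ge2$ and for any $q\in(0,1)$. We prove that the region invaded by finitely many zeros, divided by time, converges in probability to a deterministic convex body $K$. We also prove that, whatever the initial configuration, each zero brings a copy of $(1-\eps)tK$ to equilibrium in total variation by time $t$. As a consequence the dynamics has cutoff, on the torus and in a box with empty boundary, at times read off from $K$.
\end{abstract}

\section{Introduction}

In a kinetically constrained spin model (KCM), each site of $\Z^d$ is empty ($0$) or occupied ($1$). Whenever a local constraint holds, the site is refreshed at rate one, to $0$ with probability $q$ and to $1$ with probability $p=1-q$. These models come from the physics of glasses, where the relevant regime is that of small $q$; see \cite{HT25}. The constraint of FA-1f \cite{FA84} asks for an empty nearest neighbor. The Bernoulli product measure is reversible. However, an extra zero may allow a neighboring zero to be filled, so the dynamics is not attractive, and its evolution out of equilibrium is hard to control.

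Convergence to equilibrium was obtained for $q>1/2$ in \cite{BCMRT13}. Exponential convergence \cite{MV} and linear bounds on the mixing time \cite{HT24} were obtained for $q$ close to one. On $\Z$, and for $q$ above a threshold given by the contact process, Blondel, Deshayes and Toninelli \cite{BDT} proved a law of large numbers and a central limit theorem for the front, from which Ertul \cite{Ertul} derived cutoff. The survey \cite{MST} lists convergence to equilibrium and linear mixing at every $q$ as conjectures.

Here we determine the motion of the front, to first order, in every dimension $d\geq2$ and at every density. We prove a shape theorem together with relaxation up to the boundary of the shape (Theorem~\ref{thm:shape}), and cutoff from the worst initial configuration (Theorem~\ref{thm:cutoff}).

Results of this precision are known for two oriented KCM: the East model on $\Z$ \cite{Blo13,GLM15}, and the North-East model, treated by Lin and Smith \cite{LS26} after the linear bounds of Chleboun \cite{Chl26}. These proofs use orientation in an essential way. For non oriented and non monotone systems, the arguments of \cite{BDT,BCC26} couple two processes near their fronts. This is possible on $\Z$, where the front is a single point. For $d\ge2$ the front is a growing surface, and no such coupling is available.

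Our proof has three steps. In Section~\ref{sec:relax} we show that equilibrium spreads from any zero at some positive speed. We use local entropy production, a method due to Holley and Stroock \cite{HS77}; see \cite{MT26} for a recent version for systems with positive rates and a Bernoulli invariant measure.

In Section~\ref{sec:seeds} we construct the shape when the initial zeros form a Bernoulli sample of a ball. The tool is a duality of the type introduced by Sudbury and Lloyd \cite{SL95}, written in terms of centered monomials. The positivity properties of these monomials under FA-1f were recently used by G{\l}uchowski and Menz \cite{GM26} to prove ergodicity of noisy versions of the model. The duality function is bounded only if $q\ge1/2$. For smaller $q$, duality gives monotonicity only within a restricted class of laws, which is not stable under conditioning. We therefore replace the subadditive ergodic theorem by a multiscale argument and a convexity argument.

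The main step, in Section~\ref{sec:uniform}, is to exclude that some initial configuration produces a slower front. We show that a slow front would keep producing local patterns which are very unlikely under the laws of the restricted class. The noise of the dynamics allows us to read and erase a small fraction of these patterns. Their total number is then bounded in terms of the relative entropy of the initial law with respect to the class, and this entropy is small after a short time. The theorems are deduced in Section~\ref{sec:limit}.

\section{Models and main results}

\subsection{The FA-1f process}

Fix $d\ge2$ and $q\in(0,1)$. The set of sites $V$ is $\Z^d$ or the torus $\T_n=(\Z/n\Z)^d$. We write $|x|$ for the sup norm, $B(x,r)$ for the corresponding ball in $V$, and $B_r=B(0,r)$. Points of $\R^d$ used as sites are rounded to the lattice.

Let $\mu=\mathrm{Ber}(p)^{\otimes V}$, and let $\one$ be the configuration without zeros. A set $\Lambda$ is \emph{full} in $\sigma\in\{0,1\}^V$ if it contains no zero, and $\chi_\Lambda(\sigma)=\prod_{x\in\Lambda}\sigma(x)$ is the indicator of this event. We denote by $\mu_\Lambda$ the Markov kernel which resamples the spins in $\Lambda$ according to $\mu$. Kernels act on functions to their right and on measures to their left. The \emph{Bernoulli seed} on $S$ is the law $\pi^S=\delta_{\one}\mu_S$. The generator of FA-1f is
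\[
\mathcal L=\sum_{x\in V}c_x(\mu_x-1),\qquad c_x=1-\chi_{\mathcal N_x},
\]
where $\mathcal N_x$ is the set of nearest neighbors of $x$. The process is $(\sigma_t)$ and its semigroup is $P_t$.

On the torus we allow a set $U$ of unconstrained sites, at which $c_x\equiv1$. The dynamics in $\{1,\dots,n\}^d$ with empty boundary condition corresponds to $U=\{x:x_i\in\{1,n\}\text{ for some }i\}$. Unless stated otherwise, $U=\emptyset$. A site is \emph{active} if it is empty or belongs to $U$.

Total variation distance is written $\|\cdot\|$ and relative entropy $H(\cdot|\cdot)$. The constants $c,C>0$ depend on $d$ and $q$. The symbol $\psi(t)$ stands for a function $Ce^{-t^\kappa}$ with $\kappa>0$. All of these may change from line to line. A function of $t$ is \emph{negligible} if it is $O(t^{-k})$ for every $k$.

\subsection{An auxiliary process: the dual}\label{sec:dual}

On the torus, the functions
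\[
F_A(\sigma)=\prod_{x\in A}\frac{\sigma(x)-p}{q},\qquad A\subset V,
\]
form a basis. Since $\sigma(x)=p+qF_{\{x\}}(\sigma)$ and $\sigma(x)F_{\{x\}}(\sigma)=\sigma(x)$, we have
\begin{equation}\label{eq:alg}
\mu_\Lambda F_A=\I_{A\cap\Lambda=\emptyset}F_A,\qquad
\chi_\Lambda F_A=\sum_{A'\subset\Lambda}q^{|A'|}p^{|\Lambda\setminus A'|}F_{(A\setminus\Lambda)\cup A'}.
\end{equation}
Hence $\mathcal LF_A=\sum_{x\in A}(\chi_{\mathcal N_x}-1)F_A$, and $P_tF_A=\E[F_{A_t}\mid A_0=A]$. In the \emph{dual process} $(A_t)$, each $x\in A_t$ resamples its neighbors at rate one, putting each of them in the set with probability $q$. If $U\ne\emptyset$, a point of $A_t\cap U$ instead kills the dual at rate one.

For a function $f=\sum_A\hat f(A)F_A$ and a measure $\nu$, put
\[
\|f\|_F=\sum_A|\hat f(A)|,\qquad \|\nu\|_*=\sup_{A\text{ finite}}|\nu(F_A)|,
\]
so that $|\nu(f)|\le\|\nu\|_*\|f\|_F$. We have $\pi^S(F_A)=\I_{A\cap S=\emptyset}$, so $\|\pi^S\|_*=1$. In contrast, for $q<1/2$, the point mass at a configuration with $k$ zeros has norm $(p/q)^k$. Finally let
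\[
Z_t(S,\Gamma)=\P_{\pi^S}(\Gamma\text{ is full at time }t).
\]

\begin{lemma}\label{lem:dual}
The operators $P_t$, $\mu_\Lambda$ and multiplication by $\chi_\Lambda$ increase neither $\|\cdot\|_F$ nor $\|\cdot\|_*$. The function $1-Z_t(S,\Gamma)$ is nondecreasing and subadditive in each of $S$ and $\Gamma$. Moreover,
\begin{equation}\label{eq:comp}
\nu\mu_SP_t\chi_\Gamma\le\|\nu\|_*\,Z_t(S,\Gamma).
\end{equation}
\end{lemma}

\begin{proof}
The three operators act on the basis $(F_A)$ by substochastic matrices. Thus $\mu_SP_t\chi_\Gamma$ has nonnegative coefficients, and their sum is its value at $\one$. This gives $\|\mu_SP_t\chi_\Gamma\|_F=Z_t(S,\Gamma)$, and hence \eqref{eq:comp}. It also shows that $1-Z_t(S,\Gamma)$ is the probability that $A_t$ meets $S$, when $A_0$ is a Bernoulli$(q)$ subset of $\Gamma$. The claims about $S$ follow, and those about $\Gamma$ are clear from the definition.
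\end{proof}

The statements about measures and about $Z_t$ extend to $\Z^d$ by letting $n\to\infty$.

\subsection{Main results}

Let $\mathcal V_t$ be the set of sites that have been empty at some time in $[0,t]$.

\begin{theorem}\label{thm:shape}
Let $d\ge2$ and $q\in(0,1)$. There is a compact convex set $K\subset\R^d$, containing $0$ in its interior and invariant under permutations and sign changes of the coordinates, such that the following holds on $\Z^d$ for every $\eps\in(0,1)$.
\begin{enumerate}
\item There are $C,\kappa>0$ such that, for every $\sigma$ with $\sigma(0)=0$ and every $t>0$,
\[
\big\|\delta_\sigma P_t-\delta_\sigma P_t\,\mu_{(1-\eps)tK\cap\Z^d}\big\|\le Ce^{-t^\kappa}.
\]
Moreover, $\P_\sigma$-almost surely, $(1-\eps)tK\cap\Z^d\subset\mathcal V_t$ for all large $t$.
\item If $\sigma\neq\one$ has finitely many zeros, then
\[
\P_\sigma\big((1-\eps)tK\cap\Z^d\subset\mathcal V_t\subset(1+\eps)tK\big)\xrightarrow[t\to\infty]{}1.
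\]
\end{enumerate}
\end{theorem}

Let $\|\cdot\|_K$ be the norm with unit ball $K$. Let $t_{\rm mix}(\alpha)$ be the first time at which the law of the chain is within total variation distance $\alpha$ of equilibrium for every initial configuration. On the torus, $\one$ is removed from the state space.

\begin{theorem}\label{thm:cutoff}
Let $d\ge2$ and $q\in(0,1)$. For every $\alpha\in(0,1)$,
\[
\lim_{n\to\infty}\frac{t_{\rm mix}(\alpha)}n=
\begin{cases}
\frac12\|(1,0,\dots,0)\|_K&\text{in }\{1,\dots,n\}^d\text{ with empty boundary condition},\\[2pt]
\frac12\|(1,1,\dots,1)\|_K&\text{on }\T_n.
\end{cases}
\]
In particular, both families of chains have cutoff.
\end{theorem}

\begin{remark}
The outer inclusion in Theorem~\ref{thm:shape} is proved in probability, not almost surely. We obtain no quantitative bound on the fluctuations of the front or on the cutoff window. Sections~\ref{sec:seeds} and~\ref{sec:uniform} use $d\ge2$.
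\end{remark}

\subsection{Graphical construction and finite speed of propagation}

Give each site a Poisson clock of rate one, and each ring a $\mathrm{Ber}(p)$ coin. At a ring, the spin takes the value of the coin if the constraint holds. By counting paths, there is $\bar v\ge1$ with the following property. For $r\ge\bar vt$, outside an event of probability $Ce^{-r}$, no nearest neighbor path with successive rings in $[0,t]$ joins $x$ and the boundary of $B(x,r)$. In that case:
\begin{itemize}
\item the spin at $x$ during $[0,t]$ is determined by the initial spins, clocks and coins in $B(x,r)$, whatever is done outside this ball;
\item if $x$ is initially active, then $B(x,r)$ contains an active site throughout $[0,t]$, because a constrained site has an empty neighbor when it is filled.
\end{itemize}
We refer to these facts as \emph{finite speed}.

\section{Relaxation in FA-1f}\label{sec:relax}

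In this section $U$ is arbitrary. Let $\tau_x$ be the first \emph{integer} time at which $x$ is empty. The \emph{record} at time $t$ is the list of the pairs $(x,\tau_x)$ with $\tau_x\le t$.

\begin{proposition}\label{prop:relax}
There is an integer $C_0$ such that the following holds whenever $x$ is active in $\sigma$ and $t\ge C_0|x-y|$ (and $t\le n^2$, on the torus).
\begin{enumerate}
\item[(a)] Under $\P_\sigma$, resampling $\sigma_t(y)$ changes the joint law of $\sigma_t$ and the record at time $t$ by at most $\psi(t)$ in total variation.
\item[(b)] $\P_\sigma(\tau_y>t)\le\psi(t)$.
\end{enumerate}
\end{proposition}

Put $C_1=2C_0$. Resampling one site after another, we deduce that
\begin{equation}\label{eq:forget}
\|\delta_\sigma P_s-\delta_\sigma P_s\mu_{B(x,r)}\|\le\psi(r)\quad\text{if $B(x,r)$ is not full in $\sigma$ and $s\ge C_1r$.}
\end{equation}
In particular, such a ball is full at time $s$ with probability at most $\psi(r)$.

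It is enough to prove the proposition on the torus, since on $\Z^d$ the finite dimensional marginals are limits of those on tori. We use two tools, proved in the appendix. The first is a known Poincar\'e inequality (see \cite{BCMRT13}). We write $\Var_x$ and $\Ent_x$ for the variance and entropy with respect to the spin at $x$.

\begin{lemma}\label{lem:gap}
Let $\Lambda$ be a box or a lattice segment. Let $g$ be a function, and let $\bar g$ be its mean under $\mu$, given the spins outside $\Lambda$ and given that $\Lambda$ is not full. Then
\[
\mu_\Lambda\big((1-\chi_\Lambda)(g-\bar g)^2\big)\le C\sum_{x\in\Lambda}\mu_\Lambda(c_x\Var_xg).
\]
\end{lemma}

\begin{lemma}\label{lem:entropy}
Let $\nu$ be a measure of mass at most one, and let $E$ be a set with $a=\nu P_T(E)>0$. Condition the process started from $\nu$ on $\{\sigma_T\in E\}$. Let $f_{t,r}$ be the density, with respect to $\mu$, of its marginal on $B_r$ at time $t$. Put
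\[
H_t(r)=\mu(f_{t,r}\log f_{t,r}),\qquad \cD_t(r)=\sum_{|x|<r}\mu\big(c_x\Var_x\sqrt{f_{t,r}}\big).
\]
Then, for $0\le s\le t\le T$ and integers $1\le R<n/5$,
\[
H_t(R)+\int_s^t\cD_u(R)\,du\le C\big(H_s(2R)+TR^{d-2}+\log(1/a)\big).
\]
\end{lemma}

We also use the conditional entropy $h_\nu(\Lambda)=H(\nu|\nu\mu_\Lambda)$. It is convex in $\nu$ and at most $C|\Lambda|$. By the chain rule and the data processing inequality, it is nondecreasing and subadditive in $\Lambda$.

\subsection{Spreading of zeros}

Given $\delta>0$, call a measure \emph{good on $B(y,R)$} if its mass is at most one and its marginal on $B(y,R)$ has density at most $e^{\delta R^d}$ with respect to $\mu$.

\begin{lemma}\label{lem:block}
For $\delta$ small enough there are $M,R_0,c>0$ with the following property. Let $R\in[R_0,n/100]$ be even, let $T\in[MR,2MR]$, and let $\nu$ be good on $B(y,R)$. After removing mass at most $e^{-cR^d}$ from $\nu P_T$, one obtains a measure which is good on $B(y,2R)$ and on every $B(y',R)$ with $|y'-y|\le R$.
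\end{lemma}

\begin{proof}
Take $y=0$. A \emph{line} of a box is a maximal segment of the box parallel to an axis. Let $E_1$ be the event that at least half of the lines of $B_{R/2}$ in direction $e_1$ are full. Then $\mu(E_1)\le e^{-c_1R^d}$. For $s\le T$, apply Lemma~\ref{lem:entropy} to the process conditioned on $\sigma_s\in E_1$. With $a=\nu P_s(E_1)$, we have $H_0(R)\le\delta R^d+\log(1/a)$ and $H_s(R/2)\ge c_1R^d$. Hence, for $\delta$ small and $R\ge R_0(M)$,
\begin{equation}\label{eq:E1}
\nu P_s(E_1)\le e^{-2c_2R^d}\qquad(s\le T),
\end{equation}
where $c_2\in(0,1)$ does not depend on $M$.

Let $E$ be the set where the marginal density of $\nu P_T$ on $B_{2R}$ exceeds $e^{\delta R^d}$. It suffices to show that $\nu P_T(E)\le e^{-cR^d}$ for some $c\le c_2$. Assume the contrary and condition on $\sigma_T\in E$, so that $H_T(2R)\ge\delta R^d$. Since $H_0(10R)\le CR^d$, Lemma~\ref{lem:entropy} gives a time $s\le T$ with $\cD_s(5R)\le CR^{d-1}/M$. Let $\rho$ be the conditioned marginal on $B_{5R}$ at time $s$. By \eqref{eq:E1}, $\rho(E_1)=o(1)$ as $R\to\infty$.

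For a line $I$ of $B_{4R}$, let $J_I=\chi_I+(1-\chi_I)\mu_I$ be the kernel that resamples $I$ unless it is full. Put $\eps_I=\|\rho-\rho J_I\|$. Lemma~\ref{lem:gap}, applied to $g=\sqrt{f_{s,5R}}$, and the Cauchy-Schwarz inequality give
\[
\eps_I\le C\Big(\sum_{x\in I}\mu(c_x\Var_xg)\Big)^{1/2}+Cp^{|I|}.
\]
So the average of $\eps_I$ over all lines is at most $CM^{-1/2}+o(1)$.

Let $I$ and $I'$ cross at $z$, and consider the event that $z$ is the only zero of $I'$. Under $\rho J_I$ it has probability at least $q\,\rho(I\text{ not full},\,I'\text{ full})$. Under $\rho J_{I'}$ it has probability at most $p^{|I'|-1}$. Therefore
\begin{equation}\label{eq:cross}
q\,\rho(I\text{ not full},\ I'\text{ full})\le\eps_I+\eps_{I'}+o(1).
\end{equation}
Choose $x\in B_{R/2}$ and $x'\in B_{4R}$ uniformly and independently. Let $I_j$ be the line through $(x'_1,\dots,x'_{j-1},x_j,\dots,x_d)$ in direction $e_j$. Consecutive lines cross, and the law of each $I_j$ is bounded by a constant times the uniform law on lines. The line $I_d$ is uniform among lines in direction $e_d$ and is independent of $I_1$. On $E_1^c$, the line $I_1$ contains a zero with probability at least $1/2$. Thus, by \eqref{eq:cross},
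\[
\E\,\rho(I_d\text{ full})\le\rho(E_1)+2\sum_{j<d}\E\,\rho(I_j\text{ not full},\ I_{j+1}\text{ full})\le CM^{-1/2}+o(1).
\]

The density of $\rho$ with respect to $\rho\mu_I$ is at most $e^{C|I|}$. Hence
\[
h_\rho(I)\le C|I|\,\|\rho-\rho\mu_I\|\le C|I|\big(\eps_I+\rho(I\text{ full})\big).
\]
Summing over the lines in direction $e_d$, we get $H_s(4R)\le h_\rho(B_{4R})\le(CM^{-1/2}+o(1))R^d$. Lemma~\ref{lem:entropy}, between times $s$ and $T$, now yields $\delta\le C(M^{-1/2}+c)+o(1)$. This is false if $M$ is large, $c$ is small and $R$ is large.
\end{proof}

\begin{lemma}\label{lem:zeros}
If $x$ is active in $\sigma$, $C|x-y|\le t\le n^2$ and $1\le R\le t^{1/3}$, then
\[
\P_\sigma(B(y,R)\text{ is full at time }t)\le Cte^{-cR}.
\]
\end{lemma}

\begin{proof}
Fix $\delta<\log(1/p)$ for which Lemma~\ref{lem:block} holds. We may assume that $t$ is large and that $R=2^kR_0$, with $R_0$ a large even constant.

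Every pattern on $B(x,R_0)$ with a zero at $x$ appears at time $1$ with probability bounded below: empty the box starting from $x$, then fill the required sites, the farthest first. Hence $\delta_\sigma P_1\ge c_0\nu$ for a probability measure $\nu$ which is good on $B(x,R_0)$. Apply Lemma~\ref{lem:block} $k$ times, doubling the radius each time. We obtain a time $T_R\le2MR$ such that $\delta_\sigma P_{T_R}\ge c_0\nu'$, where $\nu'$ is good on $B(x,R)$ and has mass at least $1/2$.

Split the remaining time into $\lfloor(t-T_R)/MR\rfloor$ equal steps, and use Lemma~\ref{lem:block} to move the ball to $y$ and keep it there. Up to mass $te^{-cR^d}$, the measure $\nu'P_{t-T_R}$ is good on $B(y,R)$. It therefore gives mass at most $Cte^{-cR^d}$ to the event that this ball is full.

The rest of $\delta_\sigma P_{T_R}$ has mass at most $1-c_0/2$. Up to mass $Ce^{-R}$, it is carried by configurations with an active site within distance $CR$ of $x$. We restart the argument from these configurations, $R$ times in all. The time used and the displacement are $O(R^2)=o(t)$, and the remaining mass is at most $(1-c_0/2)^R$.
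\end{proof}

\subsection{Proof of Proposition~\ref{prop:relax}}

Let $t$ be large, $m=\lfloor t^{1/3}\rfloor$ and $R=\lfloor t^{1/(6d)}\rfloor$. For $s\in[t/2,t]$, let $\omega_s$ consist of the record at time $s$ outside $B(y,m)$ and the record at time $t/2$ inside $B(y,m)$. Let $\nu$ be the law of $(\sigma_s,\omega_s)$, and $f$ its density with respect to $\mu\otimes$(counting measure). Integrals against $\mu$ below include the sum over $\omega$. Write
\[
h(\Lambda)=h_\nu(\Lambda),\qquad h_z=h(\{z\})=\mu(\Ent_zf),\qquad d_z=\mu(c_z\Ent_zf).
\]

Let $\Lambda=B(y,r)$ with $r<m$. The updates of $\omega_s$ commute with $\mu_\Lambda$, so they do not increase $h(\Lambda)$. Between integer times the generator is $\sum_z(J_z-1)$, with $J_z=c_z\mu_z+1-c_z$. The effect of $J_z$ on $h(\Lambda)$ is as follows.
\begin{itemize}
\item If $z\in\Lambda$, then $h_{\nu J_z}(\Lambda)=h(\Lambda)-d_z$, by the chain rule.
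\item If $z\notin\Lambda$ has a neighbor in $\Lambda$, then $h_{\nu J_z}(\Lambda)\le h_{\nu J_z}(\Lambda\cup\{z\})\le h(\Lambda\cup\{z\})\le h(\Lambda)+h_z$.
\item Otherwise $J_z$ commutes with $\mu_\Lambda$, and $h_{\nu J_z}(\Lambda)\le h(\Lambda)$.
\end{itemize}
Put $G_r=\sum_{z\in B(y,r)}h_z$ and $D_r=\sum_{z\in B(y,r)}d_z$. By convexity in $\nu$,
\begin{equation}\label{eq:hder}
\frac d{ds}h(B(y,r))\le-D_r+G_{r+1}-G_r.
\end{equation}

On a two point space, $\Var_z\sqrt f\le\Ent_zf\le C\Var_z\sqrt f$. For $z\in B(y,m)$, split $\mu(\Var_z\sqrt f)$ according to whether $B(z,R)\setminus\{z\}$ is full or not. Lemma~\ref{lem:zeros} bounds the first part and Lemma~\ref{lem:gap} the second:
\[
h_z\le\psi(t)+C\sum_{z'\in B(z,R)}d_{z'},\qquad\text{so}\qquad G_r\le CR^dD_{r+R}+\psi(t)\quad(r\le m).
\]
Let $\eps=cR^{-d}$ and $\Phi=\sum_{0\le r<m}e^{-\eps r}h(B(y,r))$. Note that $\eps R\le1$ and $e^{-\eps m}\le\psi(t)$. Summing \eqref{eq:hder} by parts and taking $c$ small, we find
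\[
\Phi'\le-\sum_{r<m}e^{-\eps r}D_r+2\eps\sum_{r<m}e^{-\eps r}G_r+\psi(t)
\le-\eps\sum_{r<m}e^{-\eps r}G_r+\psi(t)\le-\eps\Phi+\psi(t).
\]
Hence $h_y\le\Phi\le\psi(t)$ at time $t$. By Pinsker's inequality, (a) holds with $\omega_t$ in place of the record.

To prove (b), consider integer times in $[t/2,t]$ spaced by $\lfloor\sqrt t\rfloor$. By Lemma~\ref{lem:zeros}, up to probability $\psi(t)$, there is a zero within distance $t^{1/3}$ of $y$ at each of them. Given such a zero, $y$ is empty at the next of these times with probability at least $q/2$, by what we have just proved. This gives (b). Finally, after increasing $C_0$, (b) shows that $\omega_t$ equals the record at time $t$ up to probability $\psi(t)$. This completes the proof of (a).\qed

\section{The front started from a Bernoulli seed}\label{sec:seeds}

In this section $V=\Z^d$. Put $z(y,t,r)=Z_t(B(0,r),B(y,r))$, which is nonincreasing in $r$, and define
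\[
K=\{v\in\R^d:\ t\mapsto z(tv,t,\eps t)\text{ is negligible for every }\eps>0\}.
\]

\subsection{Restart argument}

Let $1\le r\le t$ and $|y|\le3\bar vt$. Let $x_1,\dots,x_j$ be at mutual distances at least $10\bar vt$. By finite speed,
\begin{equation}\label{eq:indep}
Z_t\Big(\bigcup_iB(x_i,r),\bigcup_iB(x_i+y,r)\Big)\le z(y,t,r)^j+j\psi(t).
\end{equation}
Put $\ell=t+C_1r$. Say that $x$ \emph{fails at time $u$} if $B(x,r)$ is not full at time $u$ and $B(x+y,r)$ is full at time $u+\ell$.

\begin{lemma}\label{lem:restart}
If $\nu$ is a probability measure with $\|\nu\|_*\le1$, then for every $u\geq0$,
\[
\P_\nu(x_1,\dots,x_j\text{ all fail at time }u)\le2^j\big(z(y,t,r)^j+j\psi(r)\big).
\]
\end{lemma}

\begin{proof}
Let $\nu'$ be the measure $\nu P_u$ multiplied by $\prod_i(1-\chi_{B(x_i,r)})$. By Lemma~\ref{lem:dual}, $\|\nu'P_{C_1r}\|_*\le2^j$. By \eqref{eq:forget}, resampling $\bigcup_iB(x_i,r)$ changes $\nu'P_{C_1r}$ by at most $j\psi(r)$. Now apply \eqref{eq:comp} and \eqref{eq:indep}.
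\end{proof}

In particular, for $v\in K$, fixed $a\ge\eps>0$ and $\|\nu\|_*\le1$, the probability
\begin{equation}\label{eq:transport}
\P_\nu\big(B(x,\eps t)\text{ not full at time }0,\ B(x+atv,\eps t)\text{ full at time }(a+C_1\eps)t\big)
\end{equation}
is negligible, uniformly in $x$ and $\nu$.

The set $K$ has the symmetries of the lattice, and it is closed by monotonicity of $Z_t$. It lies in $\{|v|\le\bar v\}$ by finite speed, and contains a neighborhood of $0$ by Proposition~\ref{prop:relax}. It is also convex. Indeed, let $v''=\lambda v+(1-\lambda)v'$ with $v,v'\in K$ and $\lambda\in(0,1)$. Two applications of \eqref{eq:transport} show that $z(tv'',t',\eps t)$ is negligible for small $\eps$, where $t'=(1+2C_1\eps)t$. Since $B(tv'',\eps t)\subset B(t'v'',C\eps t')$, we get $v''\in K$.

\subsection{A finite size criterion}

\begin{proposition}\label{prop:criterion}
There is $\eps_0>0$ such that, for $\eps\le\eps_0$ and $|v|\le2\bar v$,
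\[
\liminf_{t\to\infty}z(tv,t,\eps t)<\eps^{20}\quad\Longrightarrow\quad\dist(v,K)\le C\eps.
\]
\end{proposition}

\begin{proof}
Let $y,t,r,\ell$ be as in Lemma~\ref{lem:restart}, and let $C_2=30\bar v$. We first show that, for every integer $m\ge1$,
\begin{equation}\label{eq:rec}
z(m^2y,m^2\ell,C_2mt)\le Cm^{11}\big(z(y,t,r)^3+\psi(r)\big).
\end{equation}
Since $d\ge2$, there is a coordinate vector $e$ such that $|y|$ is attained at another coordinate. Start the process from the Bernoulli seed on $B(0,C_2mt)$, and place $m$ walkers at the points $a\lceil20\bar vt\rceil e$, $1\le a\le m$. At each of the times $\ell,2\ell,\dots,m^2\ell$, a walker at $x$ moves to $x+y$ if $B(x+y,r)$ is not full, and otherwise stays. By the choice of $e$, possible positions of different walkers are at distance at least $10\bar vt$.

By \eqref{eq:forget}, up to probability $Cm^5\psi(r)$, every walker has a zero within distance $r$ at time $0$ and after each step. On this event a walker stays only when its position fails. There are $m^2$ steps and at most $m^9$ triples of possible positions. So, by Lemma~\ref{lem:restart}, outside an event whose probability is bounded by the right side of \eqref{eq:rec}, at most two walkers stay at each step. Then some walker stays at most $2m$ times, and its final ball is contained in $B(m^2y,C_2mt)$. This proves \eqref{eq:rec}.

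Take $t_0$ large, $y_0=t_0v$ and $r_0=\eps t_0$, with $z(y_0,t_0,r_0)\le\eps^{20}$. Define
\[
m_i=2^i\lceil1/\eps\rceil,\quad\ell_i=t_i+C_1r_i,\quad(y_{i+1},t_{i+1},r_{i+1})=(m_i^2y_i,\ m_i^2\ell_i,\ C_2m_it_i).
\]
Since $r_{i+1}/t_{i+1}\le C_2/m_i$, we have $\sum_ir_i/t_i\le C\eps$. Hence $y_i/t_i$ converges to a point $v'$ with $|v'-v|\le C\eps$. Since $r_{i+1}\ge t_02^{i(i-1)}$, we have $\psi(r_i)\le\eps^{60\cdot2^i}$ for all $i$ if $t_0$ is large. For $\eps_0$ small, \eqref{eq:rec} then gives by induction
\[
z(y_i,t_i,r_i)\le\eps^{20\cdot2^i}.
\]

We check that $v'\in K$. Fix $\eps'>0$. For large $t$, let $i$ be the largest index with $t_i\le\sqrt t$. As $\log t_{i+1}=O(i^2)$, the quantity $\eps^{20\cdot2^i}$ is negligible in $t$. Start from the seed on $B(0,\eps't)$, with one walker at $0$ using the parameters of scale $i$. By Lemma~\ref{lem:restart}, it moves at each of its first $\lfloor t/\ell_i\rfloor$ steps, up to a negligible probability. It then sits at $tv'+o(t)$, and the remaining time is $O(\sqrt t)$. By finite speed, $z(tv',t,\eps't)$ is negligible.
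\end{proof}

\subsection{The front does not leave the shape}

\begin{proposition}\label{prop:outer}
If $w\notin K$, there is $\alpha>0$ such that $z(tw,t,\alpha t)\to1$ as $t\to\infty$.
\end{proposition}

\begin{proof}
If the velocity $w$ were reached with positive probability, we could insert many independent attempts to use it in the middle of a long trip at a velocity $b\in\partial K$. We show that this would contradict Proposition~\ref{prop:criterion}. By finite speed we may assume $|w|\le2\bar v$. Constants may depend on $w$ in this proof.

Take an interior point $x$ of $K$ on the segment $[0,w]$, at a small Euclidean distance $\varrho$ from $\partial K$, and let $b\in\partial K$ be closest to $x$. Let $u$ be a linear form with $u(b)=1$ and $u\le1$ on $K$. Then $u(w)\ge\|w\|_K(1-C\varrho)$, so $\gamma:=u(w)-1$ is positive for small $\varrho$. Fix such a $\varrho$. The set $K$ contains a Euclidean ball tangent to $\{u=1\}$ at $b$. Hence $\|b+\xi\|_K\le1+C|\xi|^2$ for $\xi\in\ker u$, and by homogeneity
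\[
\|Mb+\xi\|_K\le M+u(\xi)+C|\xi|^2/M\qquad\text{for }|\xi|\le cM.
\]
Put $\alpha=\min\{1,\gamma/(4+6C_1)\}$. For an integer $j$, choose $x_1,\dots,x_j\in\ker u$ at mutual distances at least $11\bar v$, with $|x_i|\le Cj$. If $M$ is a large constant times $j^2$, then
\[
\|Mb+x_i\|_K\le M+\alpha,\qquad\|Mb-x_i-w\|_K\le M-1-\gamma+\alpha.
\]

Suppose that $z(tw,t,\alpha t)\le\beta$ along a sequence $t\to\infty$, for some $\beta\in(0,1)$. Let $\eps\in(0,\alpha)$ and start from the seed on $B(0,\eps t)$. Along this sequence, up to errors $o(1)$, the following events occur in succession.
\begin{enumerate}
\item At time $(M+\alpha)t$, none of the balls $B((Mb+x_i)t,\alpha t)$ is full, by the definition of $K$.
\item After a further time $C_1\alpha t$, these balls may be resampled, by \eqref{eq:forget}.
\item After a further time $t$, one of the balls $B((Mb+x_i+w)t,\alpha t)$ is not full, except with probability $\beta^j$. This follows from \eqref{eq:comp} and \eqref{eq:indep}.
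\item After a further time $(M-1-\gamma+\alpha+C_1\alpha)t$, the ball $B(2Mbt,\alpha t)$ is not full. This follows from \eqref{eq:transport}, applied to the unconditioned law for each $i$.
\item At any given time at least $C_1\alpha t$ later, the ball $B(2Mbt,\eps t)$ is not full, by \eqref{eq:forget}.
\end{enumerate}
These durations add up to at most $(2M-\gamma/2)t$. Since $\eps$ is arbitrary, the velocity $v=2Mb/(2M-\gamma/2)$ satisfies $\liminf_tz(tv,t,\eps t)\le\beta^j$ for every $\eps>0$. For large $j$, Proposition~\ref{prop:criterion} gives $\dist(v,K)\le C\beta^{j/20}$. But $u(v)-1\ge\gamma/4M$, so $\dist(v,K)\ge c/j^2$. This is a contradiction for large $j$.
\end{proof}

Compactness, finite speed and Lemma~\ref{lem:dual} now give the following.

\begin{corollary}\label{cor:outer}
For every $\eps>0$ there is $\alpha\in(0,1)$ such that
\[
Z_t\big(B(0,\alpha t),\ \Z^d\setminus(1+\eps)tK\big)\xrightarrow[t\to\infty]{}1.
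\]
\end{corollary}

\section{The front started from an arbitrary configuration}\label{sec:uniform}

\begin{theorem}\label{thm:uniform}
There is $C$ such that, for every $v\in K$ and $\eps\in(0,1)$,
\[
\sup_\sigma\ \P_\sigma\big(B(tv,\eps t)\text{ is full at time }(1+C\eps)t\big)\xrightarrow[t\to\infty]{}0,
\]
where the supremum is over all configurations on $\Z^d$ with a zero in $B(0,\eps t)$.
\end{theorem}

Fix $v$ and $\eps$. By finite speed we may work on $\T_n$, with $n$ a large constant multiple of $t$. All estimates below hold for large $n$, uniformly in the initial configuration $\sigma\neq\one$.

\subsection{A short waiting time}

\begin{lemma}\label{lem:burn}
There are a time $s_0\le\sqrt n$ and a probability measure $\rho$ with $\|\rho\|_*\le1$ such that $H(\delta_\sigma P_{s_0}|\rho)\le Cn^{d-1/4}$.
\end{lemma}

\begin{proof}
Let $f_s$ be the density of $\delta_\sigma P_s$ with respect to $\mu$. Its entropy starts below $Cn^d$ and decreases at rate at least $\cD_s=\sum_x\mu(c_x\Var_x\sqrt{f_s})$. So $\cD_{s_0}\le Cn^{d-1/2}$ for some $s_0\le\sqrt n$.

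Partition $\T_n$ into boxes $Q$ of volume of order $n^{1/4}$. Let $\rho_Q$ be the equal mixture of $\delta_\one$ and $\mu$ on $Q$, and let $\rho=\bigotimes_Q\rho_Q$. This is a mixture of Bernoulli seeds, so $\|\rho\|_*\le1$. Since $\rho$ is a product, $H(\delta_\sigma P_{s_0}|\rho)$ is at most the sum over $Q$ of the expected value of $H(\nu'|\rho_Q)$, where $\nu'$ is the conditional law on $Q$ given the spins outside $Q$.

Write $\nu'=g^2\mu$. In the notation of Lemma~\ref{lem:gap}, $\bar g^2\le1/q$ and
\[
g^2\le\chi_Qg^2+2\bar g^2+2(1-\chi_Q)(g-\bar g)^2.
\]
Hence $\nu'\le C'\rho_Q+\nu''$, where $\nu''$ has mass at most $C\sum_{x\in Q}\mu_Q(c_x\Var_xg)$. On the set where $d\nu'/d\rho_Q>2C'$, we have $\nu'\le2\nu''$. Since this density never exceeds $e^{C|Q|}$,
\[
H(\nu'|\rho_Q)\le\log(2C')+C|Q|\sum_{x\in Q}\mu_Q(c_x\Var_xg).
\]
Averaging and summing over $Q$ gives the bound $Cn^{d-1/4}+Cn^{1/4}\cD_{s_0}$.
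\end{proof}

From now on we restart the clock at $s_0$. The initial law is $\nu=\delta_\sigma P_{s_0}$, and $\P$ means $\P_\nu$.

\subsection{Local tests and a modified process}

Define the small scales
\[
t_*=\lceil(\log n)^{1/(2d)}\rceil,\qquad r=\lceil\eps t_*\rceil,\qquad\ell=1+t_*+2C_1r.
\]
Let $y$ be a lattice point nearest to $t_*v$, and let $W_x=B(x,5\bar v\ell)$. Thus $|W_x|\le C\sqrt{\log n}$. In this section, $\delta$ denotes any quantity which is $O((\log n)^{-k})$ for every $k$. For instance, $\psi(r)\le\delta$, and $z(y,t_*,r)\le\delta$ because $v\in K$.

The \emph{test} at $x$ is the function
\[
T_x(\zeta)=\big(1-\chi_{B(x,r)}(\zeta)\big)\,\big(P_{C_1r}\,\mu_{B(x,r)}P_{t_*}\chi_{B(x+y,r)}\big)(\zeta'),
\]
where $\zeta'$ equals $\zeta$ on $W_x$ and $1$ elsewhere. It takes values in $[0,1]$ and depends only on the spins in $W_x$. Since $F_A(\zeta')=F_{A\cap W_x}(\zeta)$, Lemma~\ref{lem:dual} and its proof give
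\begin{equation}\label{eq:Tnorm}
\|T_x\|_F\le\delta.
\end{equation}
The test detects delays of the front:
\begin{equation}\label{eq:Tdetect}
\P_\zeta(\tau_{x+y}>\ell)\le\E_\zeta[T_x(\sigma_1)]+\delta\qquad\text{if }\zeta(x)=0.
\end{equation}
Indeed, up to probability $\delta$, the ball $B(x,r)$ is not full at time $1$. Given such a $\sigma_1$, the ball $B(x+y,r)$ is full at time $1+C_1r+t_*$ with probability at most $T_x(\sigma_1)+\delta$, by \eqref{eq:forget} and finite speed. If it is not full, then $\tau_{x+y}\le\ell$ up to probability $\delta$, by Proposition~\ref{prop:relax}(b).

Next let $L=\lceil(\log n)^a\rceil$, where $a\ge10$ is so large that the errors in Proposition~\ref{prop:relax} satisfy $\psi(L)\le n^{-10d}$. Put $D=3C_0L$ and $N=n^2$. Partition $\T_n$ into boxes $\Lambda_i$ with sides between $L$ and $2L$, and let
\[
\tau^i=\min_{x\in\Lambda_i}\tau_x.
\]
In the \emph{modified process}, each box $\Lambda_i$ is resampled at every integer time $u\ge\tau^i+D$. We denote its law by $\tilde\P$. At an integer time $u$, the symbol $\sigma_u$ and the hitting times refer to the configuration before any resampling.

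\begin{lemma}\label{lem:modified}
The laws of the record at time $N$ under $\P$ and $\tilde\P$ differ by at most $n^{-5}$.
\end{lemma}

\begin{proof}
At integer times, the configuration and the record form a Markov chain. The modification inserts, for each $i$ and $u\le N$, the kernel which resamples $\Lambda_i$ if $\tau^i+D\le u$. By Proposition~\ref{prop:relax}(a), applied at time $\tau^i$, this kernel changes the law of the unmodified chain at time $u$ by at most $|\Lambda_i|n^{-10d}$. Markov kernels contract total variation, so the final error is at most the sum of these errors.
\end{proof}

Let $W_x^+$ consist of $W_x$ and its neighbors. Put $\Lambda_i^\circ=\{x:W_x^+\subset\Lambda_i\}$ and $S_i=\sum_{x\in\Lambda_i^\circ}T_x$. A slow front crossing $\Lambda_i$ would make $S_i$ of order $L^{d-1}$, up to powers of $\ell$. The following estimate excludes this.

\begin{proposition}\label{prop:key}
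For every integer $1\le j<D$,
\[
\Sigma_j:=\tilde\E\Big[\sum_iS_i(\sigma_{\tau^i+j})\,\I_{\tau^i\le N-D}\Big]\le C(\log n)^2\,(n/L)^d.
\]
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:key}}

Let $\lambda=n^{-1/8}$. We construct a function $f\ge1$ such that
\begin{equation}\label{eq:two}
\nu(\log f)\ge\tfrac14\lambda\Sigma_j\qquad\text{and}\qquad\log\rho(f)\le C\lambda(\log n)^2(n/L)^d.
\end{equation}
The entropy inequality $\nu(\log f)\le H(\nu|\rho)+\log\rho(f)$ and Lemma~\ref{lem:burn} then prove the proposition, because $n^{d-1/4}/\lambda\le(n/L)^d$.

\medskip\noindent\textbf{Step 1: definition of $f$.}
A \emph{word} for a box $\Lambda$ is a sequence $w=(O_0,\dots,O_N)$ of linear operators acting only on the spins of $\Lambda$. Given a word $w_i=(O_{i,u})_u$ for each box $\Lambda_i$, define the function
\[
\langle(w_i)_i\rangle=\mathbf O_0P_1\mathbf O_1P_1\cdots P_1\mathbf O_N1,\qquad\mathbf O_u=\bigotimes_iO_{i,u}.
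\]
Extend this multilinearly to linear combinations of words.

Fix $\Lambda=\Lambda_i$. Let $G_s$ be the word with multiplication by $\chi_\Lambda$ at the times $u<s$ and the identity at the other times. Then $X_s=G_s-G_{s+1}$ acts as the word with $\chi_\Lambda$ before time $s$ and $1-\chi_\Lambda$ at time $s$. It represents the event $\{\tau^i=s\}$. If $w$ consists of identities from time $u$ on, let $w[O]_u$ be obtained by putting $O$ at time $u$, and let $wE_u$ be obtained by putting $\mu_\Lambda$ at all times in $[u,N]$. Define
\[
w^0=\sum_{s=0}^NX_sE_{s+D}+G_{N+1},\qquad
w^1=\sum_{s=0}^{N-D}X_s\Big[\sum_{x\in\Lambda^\circ}T_x\,\mu_{W_x}\Big]_{s+j}E_{s+D}.
\]
The combinations $w^0_i$ describe the modified process, so $\langle(w^0_i)_i\rangle=1$. The combination $w^1_i$ also reads one test at time $\tau^i+j$ and then resamples its support. We set
\[
f=\langle(w_i^0+\lambda w_i^1)_i\rangle.
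\]

\medskip\noindent\textbf{Step 2: the noise imitates the resampling.}
Let $W=W_x$ and $\eta=1/(10|W^+|)$. Any two non full patterns $\zeta,\xi$ on $W$ are joined by at most $2|W|$ flips, each allowed by a zero in $W$: empty $W$, then fill the required sites. Fix such a sequence for each pair. Let $\mathcal A(\zeta,\xi)$ be the event that the rings in $W^+$ during $(0,\eta]$, with their coins, are exactly this sequence. Its probability is at least $e^{-C|W|\log|W|}=n^{-o(1)}$. For a configuration $\zeta$ in which $W$ is not full, put
\[
Y_x=e^{-1/10}\sum_{\xi\text{ not full}}\mu(\xi)\,\frac{\I_{\mathcal A(\zeta_W,\xi)}}{\P(\mathcal A(\zeta_W,\xi))}.
\]
Then $Y_x\le n^{o(1)}$ and $\E Y_x\ge1/2$. If $W$ is full, then $T_x=0$, and we set $Y_x=0$.

Compare two evolutions with the same clocks and coins outside $W^+$. The first starts from $\zeta$, and $\mathcal A(\zeta_W,\xi)$ occurs. The second starts from $\zeta$ with $\zeta_W$ replaced by $\xi$, and no clock rings in $W^+$ during $(0,\eta]$, an event of probability $e^{-1/10}$. The two evolutions agree at time $\eta$. Therefore
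\[
\mu_WP_1g(\zeta)\ge\E_\zeta[Y_x\,g(\sigma_1)]\qquad\text{for all }g\ge0.
\]
For several sites $x$ with disjoint sets $W_x^+$, the same argument gives this inequality with the product of the kernels $\mu_{W_x}$ and the product of the variables $Y_x$.

Expand $f$ according to which boxes read a test, and which test they read. In each term, apply the last inequality at every time at which a test is read. Summing the terms again, we obtain
\[
f(\zeta)\ge\tilde\E_\zeta\prod_i\Big(1+\lambda\,\I_{\tau^i\le N-D}\sum_{x\in\Lambda_i^\circ}T_x(\sigma_{\tau^i+j})\,Y_x\Big),
\]
where $Y_x$ is now computed from time $\tau^i+j$. Each factor lies in $[1,2]$, since $\lambda|\Lambda_i|n^{o(1)}\le1$. Jensen's inequality, the bound $\log(1+b)\ge b/2$ on $[0,1]$, and the conditional bound $\E Y_x\ge1/2$ give the first half of \eqref{eq:two}.

\medskip\noindent\textbf{Step 3: words seen by the dual.}
For an operator $O$, write $OF_A=\sum_{A'}\hat O(A,A')F_{A'}$. Expanding from right to left,
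\begin{equation}\label{eq:paths}
\langle(w_i)_i\rangle=\sum_{\mathbf A}\ \prod_{u=1}^N\hat P_1(A'_u,A_{u-1})\ \prod_i\hat w_i(\mathbf A\cap\Lambda_i)\ F_{A'_0}.
\end{equation}
The sum is over paths $\mathbf A=(A_N,A'_N,A_{N-1},\dots,A_0,A'_0)$ with $A_N=\emptyset$. The \emph{weight} of a word on a path of subsets of $\Lambda$ is $\hat w=\prod_u\hat O_u(A_u,A'_u)$, and weights are extended linearly.

A \emph{strategy} is a function of such a local path of the form
\[
\prod_{u=0}^N\gamma_u(A'_u\mid A_N,A'_N,\dots,A_u),
\]
where the $\gamma_u$ are subprobability kernels. We write $\cost(w)\le b$ if $|\hat w|$ is bounded by a nonnegative combination of strategies whose coefficients add up to $b$. The cost is subadditive. If every $\hat w_i$ in \eqref{eq:paths} is replaced by a strategy, the coefficients add up to at most one: sum successively over $A'_0,A_0,A'_1,\dots$. Hence
\begin{equation}\label{eq:cost}
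\|\langle(w_i)_i\rangle\|_F\le\prod_i\cost(w_i).
\end{equation}

For a function $g$ of the spins in $\Lambda$, define the auxiliary combination
\[
w\{g\}=\sum_{s=0}^{N-D}X_s\,[g\,\mu_\Lambda]_{s+j}\,E_{s+j+1},
\]
which is linear in $g$. With $S=S_i$, we claim that
\begin{equation}\label{eq:costs}
\cost(w^0)\le1,\quad\cost(w\{1\})\le2,\quad\cost(w\{g\})\le2N\|g\|_F,\quad\cost(w^1-w\{S\})\le1.
\end{equation}

For a local path, let $\theta=\max\{u:A_u\neq\emptyset\}$, with $\max\emptyset=-\infty$. This is the time at which the dual, running backwards, is first seen in $\Lambda$. At time $u$, a strategy knows whether $u\le\theta$, and in that case it knows $\theta$. By \eqref{eq:alg}, appending $E_u$ to a word multiplies its weight by $\I_{\theta<u}$. The weight of $w^0$ therefore telescopes:
\[
\hat w^0=\sum_{s=0}^N(\hat G_s-\hat G_{s+1})\I_{s>\theta-D}+\hat G_{N+1}=\hat G_{(\theta-D+1)^+}.
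\]
This is the strategy which uses the stochastic matrix $\hat\chi_\Lambda$ at the times $u\le\theta-D$, and the identity at the other times. In the same way, the weight of $w\{1\}$ is $\hat G_{s_1\wedge(\theta-j+1)^+}-\hat G_{s_1}$ with $s_1=N-D+1$. It is a difference of two strategies. The third bound in \eqref{eq:costs} follows term by term, because the rows of the matrix of $g\mu_\Lambda$ have $\ell^1$ norm at most $\|g\|_F$.

For the last bound, compare the terms of index $s$ in $w^1$ and $w\{S\}$.
\begin{itemize}
\item If $\theta<s+j$, their weights are equal, since both operators used at time $s+j$ send $F_\emptyset$ to $S$.
\item If $\theta\ge s+j$, the term of $w\{S\}$ has weight zero.
\item If $\theta\ge s+D$, the term of $w^1$ also has weight zero.
\end{itemize}
Only the terms of $w^1$ with $s=\theta-e$, $j\le e<D$, remain. Now $T_x\mu_{W_x}F_A=\I_{A\cap W_x=\emptyset}T_xF_A$, and $T_x$ depends only on $W_x$. So this function has norm at most $\|T_x\|_F\le\delta$, by \eqref{eq:Tnorm}. The rows of the matrix of $\sum_xT_x\mu_{W_x}$ thus have $\ell^1$ norm at most $|\Lambda|\delta$. For fixed $e$, all operators other than the identity are used at times determined by $\theta$ and not larger than $\theta$. Hence the absolute value of the weight is at most $|\Lambda|\delta$ times a sum of two strategies, one for $G_s$ and one for $G_{s+1}$. The total cost is at most $2D|\Lambda|\delta\le1$. This proves \eqref{eq:costs}.

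\medskip\noindent\textbf{Step 4: positivity.}
The cost of $w\{S\}$ may be large, since it contains about $N$ terms. We replace $S$ by a larger function which is cheaper. Let $k=\lceil5\log n\rceil$ and
\[
\Xi=\sum T_{x_1}\cdots T_{x_k},
\]
where the sum is over the ordered $k$-tuples in $\Lambda^\circ$ whose sets $W_{x_1},\dots,W_{x_k}$ are disjoint. The norm $\|\cdot\|_F$ is multiplicative on functions with disjoint supports. So $\|\Xi\|_F\le(|\Lambda|\delta)^k\le2^{-k}\le1/(2N)$.

Each $W_x$ meets at most $m_0=2^d|W_x|$ of the sets $W_{x'}$, and $0\le T_x\le1$. Choosing the $k$ sites one at a time gives $\Xi\ge((S-km_0)^+)^k$. Hence
\[
S\le k'+\Xi,\qquad k'=km_0+1\le(\log n)^2.
\]
Put
\[
w=w^0+\lambda w^1+\lambda\,w\{k'+\Xi-S\}.
\]
Each of the three summands is a sum of words made of positivity preserving operators. Therefore $f\le\langle(w_i)_i\rangle$ pointwise. By \eqref{eq:costs}, $\cost(w)\le1+\lambda(2k'+2)$. Since $\rho$ is a positive measure with $\|\rho\|_*\le1$, \eqref{eq:cost} gives
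\[
\rho(f)\le\|\langle(w_i)_i\rangle\|_F\le\exp\big(\lambda(2k'+2)(n/L)^d\big).
\]
This is the second half of \eqref{eq:two}.\qed

\subsection{Proof of Theorem~\ref{thm:uniform}}

Let $x\in\Lambda_i^\circ$, and consider the event $\{\tau^i\le N-D,\ \tau_x+\ell<\tau^i+D\}$. It is determined at time $\tau_x$. By Proposition~\ref{prop:relax}(b) and Lemma~\ref{lem:modified}, it has probability $1-O(n^{-5})$ under both $\P$ and $\tilde\P$. On this event, $\Lambda_i$ is not resampled during $[\tau_x,\tau_x+\ell]$. By finite speed we may then apply \eqref{eq:Tdetect} to the modified process at time $\tau_x$. Returning to $\P$ by Lemma~\ref{lem:modified}, we get
\[
\P(\tau_{x+y}>\tau_x+\ell)\le\sum_{j=1}^{D-1}\tilde\E\big[T_x(\sigma_{\tau^i+j})\I_{\tau^i\le N-D}\big]+\delta.
\]
At most $Cn^d\ell/L$ sites lie outside $\bigcup_i\Lambda_i^\circ$. Since $d\ge2$, Proposition~\ref{prop:key} yields
\[
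\sum_{x\in\T_n}\P(\tau_{x+y}>\tau_x+\ell)\le Cn^d\Big(\frac{(\log n)^2}{L^{d-1}}+\delta+\frac\ell L\Big)\le\frac{Cn^d}{(\log n)^8}.
\]
Let $\Delta_x=(\tau_{x+y}-\tau_x-\ell)^+\wedge L$. By Proposition~\ref{prop:relax}(b), with probability $1-o(1)$ the truncation at $L$ has no effect at any site. By the same estimate, $\E\Delta_x\le C\ell\,\P(\Delta_x>0)+\delta$. Therefore $\sum_x\E\Delta_x=o(n^d)$.

Let $m=\lfloor t/t_*\rfloor$. The ball $B(0,\eps t)$ contains a fixed positive fraction of the torus. By averaging, it contains a site $x$ such that $\sum_{b<m}\E\Delta_{x+by}=o(t)$. By finite speed during the waiting time $s_0$ and Proposition~\ref{prop:relax}(b), $\tau_x\le3C_0\eps t$ with probability $1-o(1)$. So, with probability $1-o(1)$,
\[
\tau_{x+my}\le\tau_x+m\ell+\sum_{b<m}\Delta_{x+by}\le\big(1+(3C_0+2C_1)\eps+o(1)\big)t.
\]
Finally, $|x+my-tv|\le2\eps t$ and $s_0=o(t)$. Proposition~\ref{prop:relax}(a), applied at time $\tau_{x+my}$, concludes the proof.\qed

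\section{Limit theorems}\label{sec:limit}

Theorem~\ref{thm:uniform} is uniform in the initial configuration, so the Markov property improves its error term.

\begin{corollary}\label{cor:hit}
Let $\eps\in(0,1/4)$. Consider the dynamics on $\Z^d$, or on $\T_n$ with $n\ge\eps t$ and any $U$. Suppose that $B(x,\eps t)$ contains an active site of $\sigma$, that $v\in K$, and that the segment $[x,x+tv]$ is at distance at least $\eps t/2$ from $U$. Then
\[
\P_\sigma\big(\tau_{x'}>(1+C\eps)t\big)\le\psi(t)\qquad\text{for all }x'\in B(x+tv,\eps t),
\]
where $C$ does not depend on $\eps$, and $\psi$ depends only on $d,q,\eps$.
\end{corollary}

\begin{proof}
Fix a finite $\eps/4$-net of $K$ and let $v'$ be a point of the net closest to $v$. All statements below hold up to probability $\psi(t)$. At time $2C_0\eps t$, the ball $B(x,\eps\sqrt t)$ is not full. Start a walker at $x$, with steps of duration $(1+C\eps)\sqrt t$. At the end of each step, it moves by $\sqrt t\,v'$ if the ball of radius $\eps\sqrt t$ around the new position is not full, and otherwise it stays.

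By \eqref{eq:forget}, the ball around the walker contains a zero after each step. By Theorem~\ref{thm:uniform} and finite speed, each step is a move with conditional probability at least $1-\eps$, for large $t$. By Hoeffding's inequality, $\lfloor\sqrt t\rfloor$ moves are completed within $(1+3\eps)\sqrt t$ steps. At that time there is a zero within distance $2\eps t$ of $x'$, and Proposition~\ref{prop:relax}(b) applies.
\end{proof}

\subsection{The shape theorem}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
Let $\sigma(0)=0$. Corollary~\ref{cor:hit}, used with a smaller parameter, gives $\P_\sigma(\tau_x>(1-\eps/2)t)\le\psi(t)$ for every $x\in(1-\eps)tK$. The almost sure inclusion follows from the Borel-Cantelli lemma, since $\mathcal V_t$ increases and $\eps$ is arbitrary. By Proposition~\ref{prop:relax}(a), applied at time $\tau_x$, we have $\|\delta_\sigma P_t-\delta_\sigma P_t\mu_x\|\le\psi(t)$. Summing over $x$ proves the first part.

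For the second part, only the outer inclusion remains. Let $S$ be the finite set of zeros of $\sigma$. Then $\delta_\sigma\le q^{-|S|}\pi^S$. By Lemma~\ref{lem:dual} and Corollary~\ref{cor:outer}, with probability $1-o(1)$ there is no zero outside $(1+\eps)^2tK$ at time $(1+\eps)t$. On the other hand, suppose that some site outside $(1+3\eps)tK$ becomes empty before time $t$, and consider the first one. By Proposition~\ref{prop:relax}(a), it is empty at time $(1+\eps)t$ with conditional probability at least $q/2$. Hence $\P_\sigma(\mathcal V_t\not\subset(1+3\eps)tK)\to0$.
\end{proof}

\subsection{Cutoff}

\begin{proof}[Proof of Theorem~\ref{thm:cutoff}]
Let $t_n$ be $n$ times the claimed limit. By the symmetries of $K$, the norm $\|x\|_K$ is nondecreasing in each $|x_i|$.

\emph{Upper bound.} On the torus, let $x$ be a zero of the initial configuration. The set $x+t_nK$ contains $x+[-n/2,n/2]^d$, so it covers the torus. In the box, every site is within distance $\eps t_n$ of the end of a segment parallel to an axis, of length at most $n/2$, which starts at distance $\eps t_n/2$ from $U$ and never comes closer to $U$. In both cases Corollary~\ref{cor:hit} gives $\tau_{x'}\le(1+C\eps)t_n$ for all sites $x'$, up to probability $\psi(n)$.

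By Proposition~\ref{prop:relax}(a), after a further time $\eps t_n$ we may resample all the sites with a total error $\psi(n)$. The law is then within $\psi(n)$ of $\mu$, uniformly in the initial configuration. On the torus, $\mu$ is within $p^{n^d}$ of the equilibrium measure.

\emph{Lower bound.} In the box we start from $\one$. On the torus we start from a single zero at the origin; this law is bounded by $\pi^{\{0\}}/q$, so it suffices to study the process started from $\pi^{\{0\}}$. In both cases the law $\nu_t$ at time $t$ satisfies $\nu_t(F_A)\ge0$ for all $A$, by Section~\ref{sec:dual}.

Let $\eps$ be small, let $t=(1-C\eps)t_n$, and let $s=t/m$, where the integer $m$ is fixed and so large that $10\bar vs\le\eps n$. Let $\Gamma_0$ be the $\eps n$-neighborhood of the origin (on the torus) or of $U$ (in the box). Put $\Gamma_k=\Gamma_0+(1+\eps)ksK$. We show by induction on $k\le m$ that, with probability $1-o(1)$, all zeros lie in $\Gamma_k$ at time $ks$.

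Assume this for some $k<m$. Let $\nu'$ be obtained from $\nu_{ks}$ by filling the sites outside $\Gamma_k$. Then $\|\nu'-\nu_{ks}\|=o(1)$, and
\[
\nu'(F_A)=\nu_{ks}(F_{A\cap\Gamma_k})\ge\I_{A\cap\Gamma_k=\emptyset}=\pi^{\Gamma_k}(F_A).
\]
Let $\Gamma=\T_n\setminus\Gamma_{k+1}$. The function $P_s\chi_\Gamma$ has nonnegative coefficients, so $\nu'P_s\chi_\Gamma\ge Z_s(\Gamma_k,\Gamma)$. By finite speed, replacing $U$ by $\emptyset$ changes the right side by $o(1)$. Cover $\Gamma_k$ by a bounded number of balls $B(x,\alpha s)$ with $x\in\Gamma_k$, where $\alpha$ is given by Corollary~\ref{cor:outer}. That corollary, finite speed and the subadditivity in Lemma~\ref{lem:dual} give $Z_s(\Gamma_k,\Gamma)\to1$. This completes the induction.

If $C$ is large enough, $\Gamma_m$ does not meet the ball of radius $\eps n$ around $(n/2,\dots,n/2)$. This ball is therefore full at time $t$ with probability $1-o(1)$, while at equilibrium it is full with probability $o(1)$. Letting $\eps\to0$ concludes the proof.
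\end{proof}

\appendix

\section{The Poincar\'e inequality}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
Fix the spins outside $\Lambda$. A box has a Hamiltonian path, so we may take $\Lambda=\{1,\dots,m\}$ and use only neighbors along this path. Let $\xi$ be the position of the first zero, and let $g_i=\mu(g\mid\xi=i)$.

Given $\xi=i$, the spins at $i+1,\dots,m$ have law $\mu$. The East model on these sites, with a frozen zero at $i$, has a spectral gap bounded below uniformly in the length \cite{AD02}. Hence
\[
\Var(g\mid\xi=i)\le C\sum_{x>i}\mu(c_x\Var_xg\mid\xi=i).
\]
For $i<m$, the event $\{\xi=i,\ \sigma(i+1)=0\}$ has conditional probability $q$ given $\xi=i$. The flip at $i$ is allowed on this event and maps it onto $\{\xi=i+1\}$. Therefore
\[
(g_i-g_{i+1})^2\le\frac2q\Var(g\mid\xi=i)+C\mu(c_i\Var_ig\mid\xi=i+1).
\]
Finally, $\xi$ has a truncated geometric law. By the Cauchy-Schwarz inequality with weights $p^{i/2}$, the variance of $g_\xi$ is at most $C\sum_ip^i(g_i-g_{i+1})^2$. The law of total variance concludes the proof.
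\end{proof}

\section{A local entropy inequality}

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
Let $\sigma^x$ be $\sigma$ flipped at $x$, and let $\kappa_x(\sigma)$ be the rate of this flip. Put $h_t=P_{T-t}\I_E$. The conditioned process has initial law $\nu_0=h_0\nu/a$ and flip rates $\kappa_xg_x$, where $g_x(\sigma)=h_t(\sigma^x)/h_t(\sigma)$. For $0<t<T$, the support of its law $\nu_t$ is closed under allowed flips, so the logarithms below are finite. Let $\varphi(g)=g\log g-g+1\ge0$. Differentiating $\nu_t(\log h_t)$ and using Jensen's inequality, we get
\begin{equation}\label{eq:tilt}
\int_0^T\sum_x\nu_t\big(\kappa_x\varphi(g_x)\big)\,dt=-\nu_0(\log h_0)\le\log(1/a).
\end{equation}

Let $w_r=(1-r/2R)^2$ for $0\le r\le2R$, and $a_r=w_r-w_{r+1}$ for $r<2R$. Then $\sum_ra_r=1$. Define $\Phi(t)=\sum_ra_rH_t(r)$ and
\[
u_{x,r}(\sigma)=\log\frac{f_{t,r}(\sigma^x)}{f_{t,r}(\sigma)},\qquad D_{x,r}=\mu\big(c_x\Var_x\sqrt{f_{t,r}}\big)\quad(r>|x|).
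\]
By convexity, $D_{x,r}$ is nondecreasing in $r$; it is also at most one. We have
\[
\Phi'=\sum_{|x|<2R}\nu_t\Big(\kappa_xg_x\sum_{r\ge|x|}a_ru_{x,r}\Big).
\]
Young's inequality $gu\le4\varphi(g)+4(e^{u/4}-1)$ and the convexity of the exponential give
\[
g_x\sum_{r\ge|x|}a_ru_{x,r}\le4\varphi(g_x)+2\sum_{r>|x|}a_r(e^{u_{x,r}/2}-1)+2(e^{\beta u}-1),
\]
where $\beta=a_{|x|}/2$ and $u=u_{x,|x|}$. For $r>|x|$, the constraint $c_x$ depends only on the spins in $B_r$, and so $\nu_t(\kappa_x(e^{u_{x,r}/2}-1))=-D_{x,r}$.

For the last term, group the configurations on $B_{|x|+1}$ in pairs $\{\sigma,\sigma^x\}$, labelled so that $u(\sigma)\ge0$. Let $F$ and $F'$ be the values of $f_{t,|x|+1}$ at $\sigma$ and $\sigma^x$, and let $b=e^{\beta u}-1\le2\beta e^{u/2}$. By detailed balance, the pair contributes $\mu(\sigma)\kappa_x(\sigma)$ times
\[
Fb-F'\frac b{1+b}\le(F-F')^+b+Fb^2\le2\big|\sqrt F-\sqrt{F'}\big|\sqrt F\,b+Fb^2.
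\]
Moreover, $\nu_t(e^u)\le\sum_\sigma\mu(\sigma)f_{t,|x|}(\sigma^x)\le C$. By the Cauchy-Schwarz inequality and the bound $a_r\le\sqrt{w_{r+1}}/R+R^{-2}$,
\[
2\nu_t\big(\kappa_x(e^{\beta u}-1)\big)\le C\beta\sqrt{D_{x,|x|+1}}+C\beta^2\le w_{|x|+1}D_{x,|x|+1}+CR^{-2}.
\]
Since $w_{|x|+1}D_{x,|x|+1}\le\sum_{r>|x|}a_rD_{x,r}$, summing over $x$ gives
\[
\Phi'+\sum_ra_r\cD_t(r)\le4\sum_x\nu_t\big(\kappa_x\varphi(g_x)\big)+CR^{d-2}.
\]
Integrate in time and use \eqref{eq:tilt}. The lemma follows, because $H_t(r)$ and $\cD_t(r)$ are nondecreasing in $r$ and $\sum_{r\ge R}a_r=1/4$.
\end{proof}

\end{document}
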